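\documentclass[english,12pt]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\on}{\operatorname}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\bcris}{\mathbf{B}_{\mathrm{cris}}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ra}{\rightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Periods and reductions of crystalline representations]
{Periods and reductions of $2$-dimensional crystalline
representations of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short proof of the theorem of Berger, Li and Zhu on the
reduction modulo $p$ of the crystalline representations $V_{k,a_p}$ of
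large slope. A Galois stable lattice is obtained directly, by solving
one equation in $\bcris^+$, and no Wach modules or Kisin modules are
needed. The proof works for every $p$, in the larger range
$v_p(a_p) > \lfloor k/(p+1) \rfloor$.
\end{abstract}

\begin{altabstract}
Nous donnons une preuve courte du th\'eor\`eme de Berger, Li et Zhu sur
la r\'eduction modulo $p$ des repr\'esentations cristallines $V_{k,a_p}$
de grande pente. Un r\'eseau stable s'obtient directement, en r\'esolvant
une \'equation dans $\bcris^+$, sans modules de Wach ni de Kisin. La
preuve vaut pour tout $p$, d\`es que $v_p(a_p) > \lfloor k/(p+1) \rfloor$.
\end{altabstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Fix a prime $p$, possibly $2$, and put $G_{\Qp} = \on{Gal}(\Qpbar/\Qp)$.
Our coefficients lie in a finite extension $E$ of $\Qp$. We write
$\OO_E$, $\MM_E$ and $k_E$ for its valuation ring, maximal ideal and
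residue field, and normalize the valuation by $v_p(p)=1$.

\subsection{Main results}
Let $k \geq 2$, put $h=k-1$, and let $a_p \in \MM_E$. Consider the
filtered $\phi$-module $D_{k,a_p}$ with $E$-basis $e_1,e_2$ and
\[ \begin{cases} \phi(e_1) = p^{h} e_2, \\
\phi(e_2) = -e_1 + a_p e_2,
\end{cases}
\qquad
\Fil^i D_{k,a_p} = \begin{cases}
D_{k,a_p} & (i \leq 0), \\
E e_1 & (1 \leq i \leq h), \\
0 & (i > h).
\end{cases} \]
It is admissible \cite{CF00}, and $V_{k,a_p}$ denotes the
$2$-dimensional crystalline representation with
$\dcris(V_{k,a_p}^*) = D_{k,a_p}$. We write $\overline{V}_{k,a_p}$ for
the semi-simplification of $T/\MM_E T$, where $T$ is any
$G_{\Qp}$-stable lattice in $V_{k,a_p}$.

Berger, Li and Zhu \cite{BLZ04} proved that
$\overline{V}_{k,a_p} \simeq \overline{V}_{k,0}$ when
$v_p(a_p) > \lfloor (k-2)/(p-1) \rfloor$. Our aim is to give a simpler
proof of their theorem. What the proof yields is the following.

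\begin{theo}\label{main}
Suppose that $v_p(a_p) > \lfloor k/(p+1) \rfloor$. Then $V_{k,a_p}$ and
$V_{k,0}$ contain $G_{\Qp}$-stable lattices whose reductions modulo
$\MM_E$ are isomorphic. In particular
$\overline{V}_{k,a_p} \simeq \overline{V}_{k,0}$.
\end{theo}

This contains the theorem of \cite{BLZ04} for all $p$ and $k$, because
\[ \left\lfloor \frac{k}{p+1} \right\rfloor \leq
\left\lfloor \frac{k-1}{p} \right\rfloor \leq
\left\lfloor \frac{k-2}{p-1} \right\rfloor . \]
Indeed, all three integers vanish if $k \leq p$, and if $k \geq p+1$ the
inequalities hold before taking integer parts.

The middle bound was obtained by Bergdall and Levin \cite{BL22}. For
$p>3$ and $(p+1) \nmid (k-1)$, Arsovski \cite{Ars} obtained the bound
$\lfloor (k-1)/(p+1) \rfloor + \lfloor \log_p(k-1) \rfloor$. The
expected bound is $\lfloor (k-1)/(p+1) \rfloor$ (see \cite{Gou01},
\cite[\S 2.1]{BG16} and \cite[\S 1.1]{BL22}). It agrees with that of
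theorem \ref{main} unless $p+1$ divides $k$. In a complement (theorem
\ref{sharp}) we reach it for those weights too, when $p$ is odd.

\subsection{Method of proof}
The proof in \cite{BLZ04} builds a family of Wach modules. It rests on
Fontaine's equivalence with \'etale $(\phi,\Gamma)$-modules and on the
comparison between Wach modules and $\dcris$. The proof in \cite{BL22}
rests on Kisin's theory and a descent algorithm, and that of \cite{Ars}
on the $p$-adic local Langlands correspondence. We use none of these
theories, and stay with the definition of $V_{k,a_p}$ by periods.

A vector of $V_{k,a_p}$ is determined by a period $x$, which lies in
$\Fil^h$ and satisfies
\begin{equation}\label{period}
x + p^{-h} \phi^2(x) = a_p \, p^{-h} \phi(x).
\end{equation}
Call the left hand side $L(x)$. We take a ball $\Lambda$ for a Gauss
valuation, and let $M$ be the set of $x \in \Fil^h$ such that $x$ and
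$L(x)$ lie in $\Lambda$. There are two things to check. The first is
that $L : M \ra \Lambda$ is onto, which comes down to finding a root of
a trinomial. The second is that the right hand side of (\ref{period})
lies in $\MM_E \Lambda$, which comes down to combining two linear
inequalities. The solutions of (\ref{period}) then reduce modulo $\MM_E$
to the kernel of the reduction of $L$, and $a_p$ has disappeared. The
group $G_{\Qp}$ acts on everything from the start, so there is no action
to construct.

Writing $a_p = p^m \alpha$ and looking for an object which is integral
in $\alpha$ is the strategy of \cite{BLZ04}. Solving a Frobenius
equation in characteristic $p$ and lifting by successive approximation
is the method of Fontaine and Laffaille \cite{FL82} and of
\cite[\S 5.3]{Fon94}; see also \cite{KL10} for perturbations of a
Frobenius. Our second check is a form of the three circles inequality
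for Gauss norms. What is particular to this article is the choice of $M$
and $\Lambda$, which makes these classical arguments work in every
weight.

\subsection{Plan of the article}
Chapter 2 lists the standard facts that we quote. Chapter 3 contains the
two checks and the construction of the lattices. Theorem \ref{main} is
deduced at the start of chapter 4, the rest of which consists of
complements. Chapter 5 raises two questions.

\section{Representations of $G_{\Qp}$}

\subsection{A ring of periods}\label{ring}
Let $R = \varprojlim_{z \mapsto z^p} \OO_{\Cp}$, with its valuation
$v_R(z) = v_p(z^{(0)})$. Fix $\varpi \in R$ with $\varpi^{(0)} = -p$, so
that $v_R(\varpi)=1$, and put $\xi = [\varpi] + p \in W(R)$. An element
of $W(R)[1/p]$ has a unique expansion
$x = \sum_{n \gg -\infty} p^n [z_n]$ with $z_n \in R$, and
$\phi(x) = \sum p^n [z_n^p]$. Put
\[ w(x) = \inf_n \left( n + \frac{v_R(z_n)}{p} \right). \]
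Clearly $w(\phi(x)) \geq w(x)$, and $w(g(x)) = w(x)$ for
$g \in G_{\Qp}$. We quote three facts.
\begin{enumerate}
\item The ring $R$ is the valuation ring of an algebraically closed
field of characteristic $p$. The element $\xi$ generates the kernel of
$\theta : W(R) \ra \OO_{\Cp}$, so that $\xi W(R)$ is $G_{\Qp}$-stable
and $\xi \in \Fil^1 \bcris$ (see \cite{Fon94} or
\cite[\S\S 1.1, 1.2]{Ber02}).
\item The function $w$ is a valuation: $w(xy) = w(x)+w(y)$ and
$w(x+y) \geq \min(w(x),w(y))$ (see \cite[\S 1.4]{FF18}).
\item The completion $\BB$ of $W(R)[1/p]$ for $w$ is a subring of
$\bcris^+$, compatibly with $\phi$ and $G_{\Qp}$. It is the ring
$B^+_\rho$ of \cite[\S 1.10]{FF18} for $\rho = |p|^p$, also known as
$\phi(\BB_{\max}^+)$ (see also \cite[\S 3.2]{Mel22}).
\end{enumerate}

From the definition of $w$ we read off
\begin{equation}\label{wxi}
w(\xi) = 1/p, \qquad w(\phi(\xi)) = w(\phi^2(\xi)) = 1.
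\end{equation}
The ideal $\xi^h \BB$ is $G_{\Qp}$-stable. It is closed in $\BB$,
because multiplication by $\xi^h$ shifts $w$ by a constant.

A \emph{monomial} is an element $p^n[z]$ with $n \in \mathbf{Z}$ and
$z \in R \setminus \{0\}$. Up to an error of arbitrarily large
valuation, any $b \in \BB$ is a finite sum of monomials of valuation
$\geq w(b)$: approximate $b$ in $W(R)[1/p]$ and truncate the expansion.

\subsection{Crystalline representations}\label{crys}
The usual formula for the quasi-inverse of $\dcris$ (see \cite{CF00})
identifies $V_{k,a_p}$ with the space of $E$-linear maps
$D_{k,a_p} \ra E \otimes_{\Qp} \bcris$ that respect $\phi$ and the
filtrations. If $x \in E \otimes_{\Qp} \xi^h \BB$ satisfies
(\ref{period}), then
\[ e_1 \mapsto x, \qquad e_2 \mapsto p^{-h} \phi(x) \]
is such a map. We therefore have an $E$-linear, $G_{\Qp}$-equivariant
injection
\begin{equation}\label{inj}
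\{ x \in E \otimes_{\Qp} \xi^h \BB \text{ satisfying (\ref{period})} \}
\hookrightarrow V_{k,a_p}.
\end{equation}

\section{Families of lattices}
In this chapter we put
\[ m = \left\lfloor \frac{k}{p+1} \right\rfloor, \qquad
c = \frac{pm}{p-1}, \qquad
L = 1 + p^{-h} \phi^2, \qquad U = p^{m-h} \phi. \]
The operators $L$ and $U$ on $\BB$ are continuous and $\Qp$-linear, and
they commute with $G_{\Qp}$. For $a_p = p^m \alpha$, equation
(\ref{period}) reads $(L - \alpha U)(x) = 0$. Note that $c/p = c-m$ and
$pc = c+pm$.

\subsection{Construction of periods}
On Teichm\"uller representatives, $L$ is well approximated by a
polynomial map in characteristic $p$.

\begin{lemm}\label{approx}
Let $y \in R \setminus \{0\}$. Put $z = \varpi^h y + y^{p^2}$ and
$d = \frac{1}{p} \min ( v_R(\varpi^h y), v_R(y^{p^2}) )$. Then
$w( L(\xi^h [y]) - [z] ) \geq d + 1/2$.
\end{lemm}

\begin{proof}
The difference $L(\xi^h [y]) - [z]$ is equal to
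\[ \big( \xi^h - [\varpi]^h \big) [y]
+ \big( (1 + [\varpi^{p^2}]/p)^h - 1 \big) [y^{p^2}]
+ \big( [\varpi^h y] + [y^{p^2}] - [z] \big). \]
By the binomial formula, the first term has valuation $\geq d+1-1/p$ and
the second has valuation $\geq d+p-1$. Let $t$ be whichever of
$\varpi^h y$ and $y^{p^2}$ has the smaller valuation. The third term is
$[t]$ times an element of $W(R)$ which vanishes modulo $p$, so its
valuation is $\geq d+1$.
\end{proof}

\begin{prop}\label{solve}
The map $L : \xi^h \BB \ra \BB$ has the following properties.
\begin{enumerate}
\item Every $b \in \BB$ has a preimage $x$ with $w(x) \geq w(b)$.
\item Its kernel has dimension at least $2$ over $\Qp$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $b = p^n[z]$ is a monomial. The roots of
$Y^{p^2} + \varpi^h Y - z$ lie in $R$, and the sum of their inverses is
$\varpi^h/z$. Some root $y$ therefore satisfies
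$v_R(\varpi^h y) \geq v_R(z)$, and then $v_R(y^{p^2}) \geq v_R(z)$ as
well. By lemma \ref{approx}, the element $x = p^n \xi^h [y]$ satisfies
\begin{equation}\label{step}
w(x) \geq w(b) \qquad \text{and} \qquad w(b - L(x)) \geq w(b) + 1/2.
\end{equation}
Any $b \neq 0$ is a finite sum of monomials of valuation $\geq w(b)$, up
to an error of valuation $\geq w(b)+1/2$. By additivity, (\ref{step})
has a solution $x \in \xi^h \BB$ for every $b$. Apply this again to
$b - L(x)$, and so on. The resulting series converges in $\xi^h \BB$,
and its sum proves (1).

For (2), choose $y \neq 0$ with $\varpi^h y + y^{p^2} = 0$ and let
$x = \xi^h [y]$. In lemma \ref{approx} we have $z=0$ and $d = w(x)$, so
$w(L(x)) > w(x)$. By (1) there is $x' \in \xi^h \BB$ with $L(x') = L(x)$
and $w(x') > w(x)$. Thus $x-x'$ is a nonzero element of the kernel.
Finally, the kernel is a vector space over $W(\mathbf{F}_{p^2})[1/p]$,
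since $\phi^2$ fixes this subfield of $\BB$.
\end{proof}

The next estimate is the only place where the value of $m$ matters.

\begin{prop}\label{circles}
If $x \in \xi^h \BB$ satisfies $w(x) \geq c$ and $w(L(x)) \geq c$, then
$w(U(x)) \geq c$.
\end{prop}

\begin{proof}
The hypotheses give $w(p^{-h} \phi^2(x)) \geq c$. Write $x = \xi^h y$.
By (\ref{wxi}), it suffices to show that
\[ w(y) \geq c - h/p \quad \text{and} \quad w(\phi^2(y)) \geq c
\qquad \text{imply} \qquad w(\phi(y)) \geq c-m. \]
None of these three conditions changes if we add to $y$ an element of
valuation $\geq c$, so we may assume that $y \in W(R)[1/p]$. They can
then be tested on each term of the expansion of $y$, so we may assume
that $y = p^n[z]$. With $s = v_R(z)$, we are given
\[ pn + s \geq pc - h \qquad \text{and} \qquad n + ps \geq c, \]
and we want $n+s \geq c-m$. If $n \geq 0$, then
\[ n+s \geq (n+ps)/p \geq c/p = c-m. \]
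If $n \leq -1$, then
\[ n+s \geq (pn+s) + p-1 \geq c + pm - h + p-1 \geq c-m, \]
because $(p+1)m \geq k-p = h-p+1$.
\end{proof}

\subsection{Lattices in crystalline representations}\label{latt}
Let
\[ \Lambda = \{ b \in \BB,\ w(b) \geq c \} \qquad \text{and} \qquad
M = \{ x \in \xi^h \BB,\ x \in \Lambda \text{ and } L(x) \in \Lambda \}. \]
These are closed, bounded, $G_{\Qp}$-stable $\Zp$-submodules of $\BB$,
and $M[1/p] = \xi^h \BB$. Propositions \ref{solve} and \ref{circles}
give
\begin{equation}\label{key}
L(M) = \Lambda \qquad \text{and} \qquad U(M) \subset \Lambda.
\end{equation}
Put $M_E = \OO_E \otimes_{\Zp} M$ and
$\Lambda_E = \OO_E \otimes_{\Zp} \Lambda$, and extend $L$ and $U$ by
$\OO_E$-linearity.

\begin{defi}
For $\alpha \in \MM_E$, we denote by $T_\alpha$ the kernel of
$L - \alpha U : M_E \ra \Lambda_E$.
\end{defi}

\begin{prop}\label{kernel}
For every ideal $I$ of $\OO_E$, there is a $G_{\Qp}$-equivariant
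isomorphism
\[ T_\alpha / I T_\alpha \simeq
\ker ( L - \alpha U : M_E / I M_E \ra \Lambda_E / I \Lambda_E ). \]
\end{prop}

\begin{proof}
Let $b \in \Lambda_E$. By (\ref{key}), we can choose
$x_0, x_1, \ldots \in M_E$ with $L(x_0) = b$ and $L(x_{i+1}) = U(x_i)$.
The series $\sum_i \alpha^i x_i$ converges in $M_E$, and $L - \alpha U$
sends its sum to $b$. The sequence
\[ 0 \ra T_\alpha \ra M_E \xrightarrow{L - \alpha U} \Lambda_E \ra 0 \]
is therefore exact. It remains exact modulo $I$, because $\Lambda_E$ is
torsion-free and hence flat over $\OO_E$.
\end{proof}

\begin{prop}\label{lattice}
If $a_p = p^m \alpha$, then (\ref{inj}) identifies $T_\alpha$ with a
$G_{\Qp}$-stable lattice in $V_{k,a_p}$.
\end{prop}

\begin{proof}
By (\ref{inj}), the subspace $T_\alpha[1/p]$ of $E \otimes_{\Qp} \BB$
has dimension $\leq 2$ over $E$. As $T_\alpha$ is bounded, it is free of
rank $\leq 2$ over $\OO_E$. Proposition \ref{kernel} with $I = \MM_E$
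shows that this rank does not depend on $\alpha$. For $\alpha = 0$ it is
$\geq 2$, by part (2) of proposition \ref{solve}.
\end{proof}

\section{Applications}

\subsection{Reduction modulo $p$}\label{reduc}

\begin{proof}[Proof of theorem \ref{main}]
Write $a_p = p^m \alpha$ with $\alpha \in \MM_E$. By proposition
\ref{lattice}, $T_\alpha$ and $T_0$ are stable lattices in $V_{k,a_p}$
and $V_{k,0}$. By proposition \ref{kernel}, their reductions are both
isomorphic to the kernel of
$L : k_E \otimes_{\Zp} M \ra k_E \otimes_{\Zp} \Lambda$.
\end{proof}

\begin{rema}
The higher congruences and the families of \cite{BLZ04} have
counterparts here.
\begin{enumerate}
\item By proposition \ref{kernel}, the representation
$T_\alpha / \MM_E^i T_\alpha$ depends only on $\alpha$ modulo $\MM_E^i$.
\item Let $\mathbf{T}$ be the kernel of
$L - XU : M[[X]] \ra \Lambda[[X]]$. The recursion $L(x_{i+1}) = U(x_i)$
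lifts a $\Zp$-basis of $\ker(L : M \ra \Lambda)$ to two elements of
$\mathbf{T}$. These form a $\Zp[[X]]$-basis of $\mathbf{T}$ by $X$-adic
approximation, and their values at $X = \alpha$ form a basis of
$T_\alpha$ by Nakayama's lemma. So the $T_\alpha$ are the
specializations of one representation of rank $2$ over $\Zp[[X]]$.
\end{enumerate}
\end{rema}

\subsection{Weights divisible by $p+1$}
The proof of theorem \ref{main} is complete. We now show that a small
change in $\Lambda$ lowers the bound by one when $p+1$ divides $k$.

\begin{theo}\label{sharp}
If $p$ is odd, the conclusions of theorem \ref{main} hold as soon as
$v_p(a_p) > \lfloor (k-1)/(p+1) \rfloor$.
\end{theo}

\begin{proof}
We may assume that $p+1$ divides $k$. In this proof we take
$m = k/(p+1) - 1$, so that $h = (p+1)m + p$, and we define $c$ and $U$
using this $m$. Call a monomial $p^n[z]$ \emph{good} if its valuation is
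$\geq c$ when $n \neq -1$, and $\geq c+1/2$ when $n=-1$. Let $\Lambda'$
be the closure of the $\Zp$-span of the good monomials. It is
$G_{\Qp}$-stable, and contains all elements of valuation $\geq c+1/2$.
Let
\[ M' = \{ x \in \xi^h \BB,\ w(x) \geq c,\ L(x) \in \Lambda'
\text{ and } U(x) \in \Lambda' \}. \]
The arguments of \S\ref{latt} and \S\ref{reduc} apply unchanged to $M'$
and $\Lambda'$, once we know that $L(M') = \Lambda'$.

The iteration in the proof of proposition \ref{solve}, started from an
element of $\Lambda'$, needs only good monomials: after the first step,
all errors have valuation $\geq c+1/2$. As $M'$ is closed, it is enough
to show that for a good monomial $b = p^n[z]$, the element
$x = p^n \xi^h [y]$ chosen there lies in $M'$. By (\ref{step}), only the
condition $U(x) \in \Lambda'$ needs checking. With $s = v_R(y)$, we have
\[ pn+s \geq p \, w(b) - h, \qquad n+ps \geq w(b), \qquad
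w(U(x)) = m+n+s. \]

If $n \geq 1$, the second inequality gives
$w(U(x)) \geq c + n(1-1/p) \geq c+1/2$.

If $n \leq -1$, the first gives
$w(U(x)) \geq c + p(w(b)-c) - p - (p-1)n$. This is at least $c+p/2-1$
for $n=-1$, and at least $c+p-2$ for $n \leq -2$. Both are $\geq c+1/2$
since $p \geq 3$.

If $n=0$, then
\[ U(x) = \sum_{j=0}^h \binom{h}{j} \, p^{m-j} [\varpi^{pj} y^p]. \]
The monomials in this sum have valuation $m+s \geq m + c/p = c$, so they
are good, except possibly for $j=m+1$. That one has coefficient
$\binom{h}{m+1} = p \binom{h}{m}$, so the corresponding term has
valuation $\geq c+1$. Hence $U(x) \in \Lambda'$ in every case.
\end{proof}

\subsection{Application to modular forms}
Let $f$ be a normalized newform of weight $k \geq 2$ on $\Gamma_0(N)$,
with $p \nmid N$ and with coefficients viewed in $\Qpbar$. Write $V_f$
for its $p$-adic Galois representation restricted to $G_{\Qp}$. We quote
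two facts from \cite{Bre03} (see also \cite[\S 4]{BLZ04}). If
$v_p(a_p(f))>0$, then $V_f \simeq V_{k,a_p(f)}$. If $(p+1) \nmid (k-1)$,
then $\overline{V}_{k,0}$ is absolutely irreducible.

\begin{coro}
If $p$ is odd and $\overline{V}_f$ is reducible, then
$v_p(a_p(f)) \leq \lfloor (k-1)/(p+1) \rfloor$.
\end{coro}

\begin{proof}
Otherwise $\overline{V}_f \simeq \overline{V}_{k,0}$ by theorem
\ref{sharp}. This is irreducible, because $k-1$ is odd and $p+1$ is
even.
\end{proof}

This bound originates in the computations of Gouv\^ea \cite{Gou01}.
Under genericity assumptions, Liu, Truong, Xiao and Zhao \cite{LTXZ}
deduced it from their work on the ghost conjecture.

\section{Open questions}
\begin{enumerate}
\item The proof of theorem \ref{sharp} uses $p \geq 3$. When $p=2$ and
$3$ divides $k$, we have only proved the bound $k/3$. Is there a choice
of $\Lambda'$ which gives $\lfloor (k-1)/(p+1) \rfloor$ for all primes
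at once?
\item The deduction of proposition \ref{kernel} from (\ref{key}) is
formal. Can one find equally explicit pairs $(M,\Lambda)$ around a point
$a_p \neq 0$, or for filtered $\phi$-modules of higher dimension?
\end{enumerate}

\end{document}
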